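\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{paralist}
\usepackage[colorlinks=true]{hyperref}
\hypersetup{urlcolor=blue,citecolor=blue,linkcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\mR{{\mathbb R}}
\def\mM{{\mathbb M}}
\def\mE{{\mathbb E}}
\def\vu{{\mathbf u}}
\def\vw{{\mathbf w}}
\def\ep{\varepsilon}
\def\pa{\partial}
\def\ka{\kappa}
\def\la{\lambda}
\def\fco{{\mathsf F}}
\def\DC{{\mathsf D}_\gamma}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\tP{\widetilde\Pi_N}
\def\hP{\widehat\Pi_N}
\def\tL{\widetilde L}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
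\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}

\title[Nonlinear Hough waves and tides]{Nonlinear Hough waves and tides\\ on a fast rotating surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rotating shallow water equations, Laplace's tidal equations, Hough modes, travelling waves, transonic flow, small divisors, zonal flows}

\begin{document}

\begin{abstract}
We prove that, for almost every ratio of the Froude number to the Rossby number, each non-zonal normal mode of the shallow water equations on a rotating sphere is the leading term of an exact, smooth travelling wave. The wave exists for all time and for every sufficiently small Froude number. On an arbitrary surface of revolution with an arbitrary zonal Coriolis parameter, we likewise construct a smooth nonlinear tide for every uniformly rotating potential. Both results include the transonic case, in which the problem is quasilinear, changes type and has small divisors. Resonances are avoided by tuning a weak zonal current.
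\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\mM$ be a smooth surface of revolution diffeomorphic to the sphere, and let $J$ be the counterclockwise rotation of tangent vectors by a right angle. An inviscid layer of fluid on $\mM$, subject to a tidal potential $V$, obeys the rotating shallow water equations
\begin{subequations}\label{RSW}
\begin{align}
\pa_t\vu+\nabla_\vu\vu&=-\frac1\delta\nabla(h-V)-\frac\fco\ep J\vu,\\
\pa_th+\nabla_\vu h+h\dv\vu&=-\frac1\delta\dv\vu .
\end{align}
\end{subequations}
Here $\delta$ and $\ep$ are the Froude and Rossby numbers, and the Coriolis parameter $\fco$ is smooth and \emph{zonal}, that is, invariant under rotation about the axis. The depth is $1+\delta h$, and the mass is fixed by $\int_\mM h=0$. Up to a reflection, this is the scaling of Cheng and Schochet \cite{CS19}. We keep $\mu:=\delta/\ep$ fixed; its square is Lamb's parameter. The linear part of \eqref{RSW}, known as Laplace's tidal equations, is then governed by $\delta^{-1}\cL$, where
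\[
\cL(\vu,h):=(\nabla h+\mu\fco J\vu,\ \dv\vu).
\]

Let $\la$ be the longitude, $Z=\pa_\la$ the generator of rotations and $r=|Z|$ the distance to the axis. Define the zonal function $z$ by $\nabla z=JZ$ and $\int_\mM z=0$. The metric is $r^{-2}dz^2+r^2d\la^2$, and the smooth zonal functions are the smooth functions of $z\in[z_-,z_+]$. A prime on such a function means $d/dz$. On the unit sphere $r^2=1-z^2$, and the physical Coriolis parameter is $\fco=z$. We write $\|\cdot\|_k$ for the $H^k$ norm, and $\|\cdot\|$, $\langle\,,\rangle$ for the $L^2$ norm and inner product.

A field \emph{travels with speed $c$} if at time $t$ it equals a fixed profile rotated through the angle $ct/\delta$. A \emph{Hough mode of speed $c$} is the real part of an eigenfunction of $\cL$ with zonal wavenumber $m\ge1$ and eigenvalue $imc$. These are the Rossby, gravity, Kelvin and mixed waves of the linear theory \cite{Hough,LH}. By \cite{CS19}, solutions of \eqref{RSW} on the sphere with $V=0$ stay smooth on a fixed time interval as $\delta\to0$, and are asymptotic there to modulated superpositions of eigenfunctions of $\cL$. Beyond that interval one expects compressive waves to steepen and break. Our first theorem shows that every Hough mode nevertheless has a nonlinear counterpart that never breaks.

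\begin{theorem}\label{thm:Hough}
Let $\mM$ be the unit sphere, $\fco=z$ and $V=0$. For almost every $\mu>0$ the following holds. Let $(\vu_0,h_0)$ be any Hough mode, $c$ its speed, and $k\ge0$. There are $\delta_0,C>0$ such that for \emph{every} $\delta\in(0,\delta_0]$ the system \eqref{RSW} has a $C^\infty$ travelling solution whose profile $(\vu,h)$ and speed $c_\delta$ satisfy
\[
\int_\mM h=0,\qquad\|(\vu,h)-(\vu_0,h_0)\|_k\le C\delta,\qquad|c_\delta-c|\le C\delta^2 .
\]
\end{theorem}

These solutions are periodic in time and bounded in $H^k$ uniformly in $t\in\mR$ and $\delta$. They keep a fixed positive distance from all zonal flows. Hence the time-average cannot be removed from the zonal approximation in \cite[Theorem 3]{CS19}, however long one waits.

The second theorem concerns the tide that a body in a circular equatorial orbit raises on a planet covered by an ocean. The number $\nu$ fixes the ratio of the planet's rotation rate to the angular velocity of the potential, so ``almost every $\mu$'' means almost every depth of the ocean.

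\begin{theorem}\label{thm:tide}
Let $\mM$, $\fco$ and $\nu\ne0$ be arbitrary. For almost every $\mu>0$ the following holds with $c=\mu/\nu$. Given $k\ge0$ there are $s,\delta_0,C>0$ such that, for \emph{every} smooth potential $V$ travelling with speed $c$ with $\|V\|_s\le1$ and \emph{every} $\delta\in(0,\delta_0]$, the system \eqref{RSW} has a $C^\infty$ solution travelling with speed $c$. Its profile satisfies
\[
\int_\mM h=0,\qquad\|(\vu,h)-(\vu_0,h_0)\|_k\le C\delta,
\]
where $(\vu_0,h_0)$ is a smooth solution, independent of $\delta$, of $(\cL-c\pa_\la)(\vu_0,h_0)=(\nabla V,0)$.
\end{theorem}

\begin{remark}
An exceptional set of $\mu$ is necessary in Theorem \ref{thm:tide}: if a Hough mode has speed $c$, the linear equation is not solvable for all $V$. We make no claim of uniqueness, stability or continuity in $\delta$ in either theorem.
\end{remark}

In the frame of the wave, the fluid moves with speed close to $|c|r$, while gravity waves have speed close to $1$. If $|c|\max r<1$, as for slow Rossby waves, the problem is elliptic and is within reach of classical bifurcation theory. The substance of the theorems is the case $|c|\max r>1$, where the flow is subsonic near the poles and supersonic in one or more belts. This is the case for the gravity and Kelvin modes, whose speeds at $\mu=0$ are $\pm\sqrt{\ell(\ell+1)}/m$ with $\ell\ge m$. It is also the case for the lunar tide on Earth, where $|c|$ is about $2$.

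The recent article \cite{CS26} proves uniform bounds and convergence to zonal flows on the sphere, again on bounded time intervals. Nonlinear Kelvin and Rossby waves on the sphere have been studied by expansions and computation in \cite{BZ,CF}, and explicit tilted rigid rotations over a special bottom appear in \cite{LHD}. Rigorous bifurcation results are available for incompressible models, which lead to elliptic equations: see \cite{CG} for Rossby--Haurwitz waves and \cite{MW} for tides in a planar annulus. Shock-free periodic sound waves in one dimension are the subject of \cite{TY}. We know of no earlier proof that transonic Hough modes or tides persist in \eqref{RSW}. By contrast, smooth transonic flows past a profile do not in general survive perturbation \cite{Mor}.

Several ideas below come from earlier work. Straightening a Diophantine characteristic flow, and then removing lower order terms one at a time, follows the work of Iooss and Plotnikov on water waves \cite{IP}; see also \cite{AM}, and \cite{HSV,CL} for linear problems. The use of paraproducts in place of a Nash--Moser iteration goes back to H\"ormander and was developed for small divisors in \cite{Del,AS}. Measure estimates by monotonicity of eigenvalues are used in \cite{BB}. Our contributions are a reduction that is valid across the sonic lines, and the use of the zonal kernel of $\cL$ as a source of parameters. The latter is the reason why no amplitude has to be excluded.

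\subsection{Loss of derivatives and of solvability}
Two examples show why the ordinary implicit function theorem does not apply.
\medskip

\noindent{\bf Example 1}. On the unit sphere with $\fco=0$, the linear tide satisfies $(c^2\pa_\la^2-\Delta)h=-\Delta V$. The operator on the left has eigenvalues $\ell(\ell+1)-c^2m^2$, $|m|\le\ell$. For $|c|>1$ infinitely many of them are $O(\ell)$, and for a dense set of such $c$ one of them is zero. So the inverse never regains the two derivatives that the nonlinear terms consume.\hfill$\square$
\medskip

\noindent{\bf Example 2}. On the two-dimensional torus, $\pa_\theta v-\alpha\pa_\la v=f$ has a smooth solution for every smooth $f$ of mean zero if $\alpha$ is Diophantine. If $\alpha$ is rational, $f$ must satisfy infinitely many conditions. In our problem the characteristics bounce between two sonic lines and form a flow on a torus. Its rotation number $\alpha$ depends on the unknown solution, so an arithmetic condition on $c$ and $\mu$ alone does not control it.\hfill$\square$
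\medskip

In Section \ref{sec:stream} we write the problem as a symmetric system and introduce the zonal currents. In Section \ref{sec:comm} we construct frequency cut-offs that almost commute with the linearized operator. Section \ref{sec:tune} shows how one parameter removes all resonances, and Section \ref{sec:fix} contains the resulting implicit function theorem. Theorems \ref{thm:Hough} and \ref{thm:tide} are proved in Section \ref{sec:proofs}. The geometry of the characteristics is treated in Section \ref{sec:geo}.

\section{\bf Stream function and zonal flows}\label{sec:stream}

From now on $(\vu,h,V)$ stands for $\delta$ times the original variables. We seek small solutions of
\be\label{profile}
-c\,\pa_\la\vu+\nabla_\vu\vu+\nabla(h-V)+\mu\fco J\vu=0,\qquad\dv\big((1+h)(\vu-cZ)\big)=0,
\ee
where $c\neq0$ and $\pa_\la\vu$ is the Lie derivative. With $\curl=-\dv J$ we have
\be\label{ident}
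\nabla_\vu\vu=(\curl\vu)J\vu+\tfrac12\nabla|\vu|^2,\qquad\pa_\la\vu=(\curl\vu)\nabla z+\nabla(Z\cdot\vu).
\ee

The unknown will be a section $U=(\vu,h,\psi)$ of $\mE:=T\mM\oplus\mR^2$. Let $G'=\fco$ and $\Psi=cz+\psi$. For a smooth function $\Phi$ of one variable, the classical Bernoulli function, put
\begin{gather*}
\cD U:=(-J\nabla\psi,\ 0,\ \curl\vu),\\
W(U):=\tfrac12(1+h)|\vu|^2-chZ\cdot\vu+\tfrac12h^2+c\mu Gh+\mu\fco\psi-(1+h)\Phi(\Psi).
\end{gather*}
The operator $\cD$ is symmetric, and the equation $\cD U+\pa_UW=(0,V,0)$ reads
\begin{subequations}\label{sys}
\begin{align}
(1+h)\vu-chZ&=J\nabla\psi,\label{sys:a}\\
h+\tfrac12|\vu|^2-cZ\cdot\vu+c\mu G-V&=\Phi(\Psi),\label{sys:b}\\
\curl\vu+\mu\fco&=(1+h)\Phi'(\Psi).\label{sys:c}
\end{align}
\end{subequations}

\begin{lemma}\label{lem:sys}
For any $\Phi$, a smooth solution of \eqref{sys} with $1+h>0$ solves \eqref{profile}.
\end{lemma}

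\begin{proof}
Let $\vw=\vu-cZ$ and $q=(\curl\vu+\mu\fco)/(1+h)$. Equation \eqref{sys:a} says $(1+h)\vw=J\nabla\Psi$, which gives the mass equation. By \eqref{ident} and \eqref{sys:b}, the left side of the momentum equation equals
\be\label{residual}
(1+h)qJ\vw+\nabla\Phi(\Psi)=\big(\Phi'(\Psi)-q\big)\nabla\Psi .
\ee
This vanishes by \eqref{sys:c}.
\end{proof}

\subsection{Zonal currents}
Given a smooth function $g(z)$, define $h_1(z)$ and $\Omega(z)$ by
\be\label{h1}
h_1'=-\mu\fco\Omega,\qquad\Omega=\tfrac c2(g-h_1),\qquad\int h_1\,dz=0 .
\ee
The solution exists and is unique, because the homogeneous ODE for $h_1$ has a positive solution. For small $\ka$, the formulas
\[
\bar\vu=\ka\Omega Z,\qquad\bar h'=-\ka\mu\fco\Omega+\tfrac12\ka^2\Omega^2(r^2)',\qquad\int\bar h\,dz=0
\]
define a steady zonal flow. It solves \eqref{profile} with $V=0$ and any speed $\tilde c$.

For $\tilde c$ near $c$, define $\bar\psi(z)$ by \eqref{sys:a} with speed $\tilde c$ and $\bar\psi(z_-)=0$. Then $\bar\Psi'=(1+\bar h)(\tilde c-\ka\Omega)\ne0$. So \eqref{sys:b} defines a function $\Phi_{\ka,\tilde c}$, smooth in all its variables, and \eqref{sys:c} follows from \eqref{residual}. Here and below, functions of $z$ are extended smoothly to a slightly larger interval.

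We have obtained solutions $\bar U(\ka,\tilde c)$ of \eqref{sys} with $\bar U(0,\tilde c)=0$. The Hessian $\bar A(\ka,\tilde c)$ of $W$ at $\bar U$ is given, for $v=(\vu,h,\psi)$, by
\be\label{Abar}
\bar Av\cdot v=(1+\bar h)|\vu|^2-2(\tilde c-\ka\Omega)hZ\cdot\vu+h^2-2\bar qh\psi-\frac{\bar q'}{\tilde c-\ka\Omega}\psi^2,\qquad\bar q=\frac{\curl\bar\vu+\mu\fco}{1+\bar h}.
\ee

\subsection{The state of rest}
Put $A_0:=\bar A(0,c)$ and $L_0:=\cD+A_0$. The components of $L_0v$ are
\[
f_1=\vu-chZ-J\nabla\psi,\qquad f_2=h-cZ\cdot\vu-\mu\fco\psi,\qquad f_3=\curl\vu-\mu\fco h-\tfrac\mu c\fco'\psi .
\]
If $f_1=0$, then \eqref{ident} gives
\be\label{linear}
(\cL-c\pa_\la)(\vu,h)=(\nabla f_2-cf_3\nabla z,\ 0).
\ee
If $L_0v=0$ and $v$ has wavenumber $m$, then $\psi$ and $y=Z\cdot\vu$ satisfy, between the poles,
\be\label{ODE}
\pa_z\psi=ch-r^{-2}y,\qquad\pa_zy=-m^2r^{-2}\psi-\mu\fco h-\tfrac\mu c\fco'\psi,\qquad\text{with }h=cy+\mu\fco\psi .
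\ee

\begin{lemma}\label{lem:rest}
Consider smooth sections only.
\begin{enumerate}[(i)]
\item In wavenumber $m\ne0$, the map $v\mapsto(\vu,h)$ is a bijection from $\ker L_0$ to $\ker(\cL-imc)$.
\item If $L_0v=0$, then $c\langle\pa_cA_0v,v\rangle=-\|\vu\|^2-\|h\|^2$ and $\mu\langle\pa_\mu A_0v,v\rangle=\|\vu\|^2-\|h\|^2$.
\item There is a finite-dimensional space $\cB$ of sections of the form $(0,b(z),b'(z)/c)$, containing $(0,1,0)$, such that the only zonal $v$ with $v\perp\cB$ and $L_0v\in\cB$ is $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map is well defined by \eqref{linear}, and injective because $f_1=0$ determines $\psi$. For an eigenfunction, $\vu-chZ$ is divergence-free, so there is $\psi$ of wavenumber $m$ with $f_1=0$. The $Z$ component of \eqref{linear} then gives $f_2=0$, and hence $f_3=0$.

(ii) Pair $L_0v=0$ with $(\vu,h,-\psi)$ and with $(-\vu,h,\psi)$.

(iii) For any finite-dimensional $\cB$ of the stated form, let $\cK(\cB)$ be the space of zonal $v\perp\cB$ with $L_0v\in\cB$. It is finite-dimensional by \eqref{ODE}. Choose $\cB$ to minimize its dimension, and suppose $0\ne v\in\cK(\cB)$.

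If $v$ were orthogonal to all sections $(0,b,b'/c)$, then $ch=\psi'$ and $\psi(z_\pm)=0$. From $f_1=0$ we would get $\vu=0$, and
\[
0=\langle L_0v,v\rangle=\int_\mM\Big(h^2-\tfrac\mu c(\fco\psi^2)'\Big)=\|h\|^2
\]
would give $v=0$. So $\langle v,B_*\rangle\ne0$ for some $B_*=(0,b,b'/c)$.

Let $\tilde v\in\cK(\cB+\mR B_*)$. Then $\langle L_0\tilde v,v\rangle=\langle\tilde v,L_0v\rangle=0$, which forces $L_0\tilde v\in\cB$. Thus $\cK(\cB+\mR B_*)$ is a subspace of $\cK(\cB)$ that does not contain $v$, contrary to minimality.
\end{proof}

We fix a basis $B_i=(0,b_i,b_i'/c)$, $1\le i\le d$, of $\cB$.

\section{\bf Commutator}\label{sec:comm}

\subsection{Belts and Diophantine conditions}
Call $c$ \emph{regular} if $1/|c|$ is a regular value of $r$, and assume this from now on. The set $\{|c|r\ge1\}$ then consists of finitely many closed annuli, possibly none, which we call \emph{belts}.

The letter $A$ denotes a real symmetric field of endomorphisms of $\mE$, and $|A|$ is its $C^{k_*}$ norm, where $k_*$ is a large fixed integer. For $A$ near $A_0$ put
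\[
L_A=\cD+A,\qquad p_A(\xi)=A_{hh}\,(A_{\vu\vu}\xi\cdot\xi)-(A_{\vu h}\cdot\xi)^2,\qquad\Sigma_A=\{p_A=0\}\subset T^*\mM\setminus0 .
\]
In particular
\be\label{pbar}
p_{A_0}=|\xi|^2-c^2\xi_\la^2,\qquad p_{\bar A}=(1+\bar h)|\xi|^2-(\tilde c-\ka\Omega)^2\xi_\la^2 .
\ee
A smooth rotation-invariant $A_1$ is \emph{transversal} if $\pa_\ka p_{A_0+\ka A_1}|_{\ka=0}>0$ on $\Sigma_{A_0}$. Given such an $A_1$, a \emph{$\rho$-curve} is a family $A(\ka)$, $|\ka|\le\ka_0\le1$, with
\[
|A(\ka)-A_0|\le\rho,\qquad|A(\ka)-A(\ka')-(\ka-\ka')A_1|\le\rho|\ka-\ka'| .
\]
For $\gamma>0$, let $\DC$ be the set of $\alpha$ such that $|\alpha-j/n|\ge\gamma n^{-11}$ for all integers $j$ and $n\ge1$.

We call a function depending on $A$ \emph{controlled} if any prescribed $C^k$ norm of it is bounded uniformly in $A$, once $k_*$ is large and $|A-A_0|$ is small. The bounds may depend on $\gamma$. Only finitely many such norms will be needed, and they determine $k_*$. The next lemma is proved in Section \ref{sec:geo}.

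\begin{lemma}\label{lem:geo}
For $A$ near $A_0$, the set $\Sigma_A$ lies over small deformations of the belts. Each belt carries a rotation number $\alpha(A)>0$, continuous in $A$, with the following properties.
\begin{enumerate}[(i)]
\item $\alpha(A_0)$ is a smooth function of $c$ alone, with nonzero derivative.
\item If $\alpha=\alpha(A)\in\DC$, there are coordinates $(X,Y)\in\mR\times(\mR/2\pi\mathbb Z)$ near the belt, controlled together with their inverse, in which $\Sigma_A$ is the zero set of
\[
p^\flat=\zeta^2-4\alpha^2(1-X^2)\eta^2 .
\]
Here $(\zeta,\eta)$ are the dual variables. On $|\xi|=1$ the ratios $(p_A/p^\flat)^{\pm1}$ are controlled. On $\Sigma_A$ the ratio $|c\eta|/|\xi|$ tends to $1$ as $A\to A_0$.
\item For transversal $A_1$ there is $\alpha_1\ne0$ such that, along any $\rho$-curve with $\rho$ small,
\begin{gather}
|\alpha(A(\ka))-\alpha(A_0)-\alpha_1\ka|\le\tfrac12|\alpha_1\ka|+C|A(0)-A_0|,\label{rot1}\\
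|\alpha(A(\ka))-\alpha(A(\ka'))|\ge\tfrac12|\alpha_1||\ka-\ka'|\qquad\text{if }\alpha(A(\ka'))\in\DC.\label{rot2}
\end{gather}
\end{enumerate}
\end{lemma}

Let $\Lambda=\sqrt{-\Delta}$, with the Hodge Laplacian on vector fields. It commutes with $\cD$. For dyadic $N\ge1$, let $\Pi_N$, $\tP$, $\hP$ be its spectral projections on $[N,2N)$, $[N/4,8N]$, $[N/8,16N]$. The range $E_N$ of $\tP$ has dimension $O(N^2)$. Put
\[
\sigma_N(A):=\inf\{\|L_Av\|:\ v\in E_N,\ \|v\|=1\}.
\]
We call $(c,\mu)$ \emph{Diophantine} if $c$ is regular and there are $\gamma,N_0>0$ such that
\be\label{dioph}
|\alpha(A_0)-j/n|\ge2\gamma n^{-3}\ \text{ for all $j,n$ and all belts},\qquad\sigma_N(A_0)\ge2N^{-8}\ \text{ for }N\ge N_0 .
\ee
With these constants, we call $A$ \emph{good} if it satisfies the weaker conditions
\be\label{good}
\alpha(A)\in\DC\ \text{ for all belts},\qquad\sigma_N(A)\ge N^{-54}\ \text{ for }N\ge N_0 .
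\ee

\subsection{Finding a commuting cut-off}
The lower bound in \eqref{good} applies only to sections localized in frequency. An ordinary cut-off has a commutator with $L_A$ far larger than $N^{-54}$, so the cut-off has to be adapted to $A$.

We use the semiclassical calculus \cite{Zw} with $\hbar=1/N$ on compact subsets of $T^*\mM\setminus0$. Its expansions for products, coordinate changes and parametrices, truncated at a fixed order, have remainders bounded by finitely many derivatives of the data. They therefore apply uniformly to controlled symbols.

Write $\vu=\nabla\Lambda^{-1}\phi+J\nabla\Lambda^{-1}\chi$. Apart from constants, this identifies sections unitarily with quadruples $(\phi,h,\chi,\psi)$, and $\cD v=(0,0,-\Lambda\psi,-\Lambda\chi)$. The operator $\tL_A:=\diag(1,1,\hbar,\hbar)L_A$ has principal symbol
\be\label{symbol}
\begin{pmatrix}\widehat A&*\\0&-|\xi|\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\end{pmatrix},\qquad\det\widehat A=\frac{p_A}{|\xi|^2},
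\ee
where $\widehat A$ is the Hermitian matrix of $A$ on the vectors $(i\xi/|\xi|,0,0)$ and $(0,1,0)$. Thus $\tL_A$ is elliptic off $\Sigma_A$.

\begin{lemma}\label{lem:comm}
Let $(c,\mu)$ be Diophantine and $\tau:=55$. For all good $A$ near $A_0$ and all dyadic $N$,
\be\label{dyadic}
\|\Pi_Nv\|\le CN^\tau\|\tP L_Av\|+CN^{-1}\|v\| .
\ee
\end{lemma}

\begin{proof}
We may assume that $N$ is large. The sign $\equiv$ denotes equality up to $O(\hbar^{60})$ from $H^{-1}$ to $H^1$, microlocally in the region under consideration. Fix a belt, use the coordinates of Lemma \ref{lem:geo}(ii), and work near $\Sigma':=\Sigma_A\cap\{0.3\le|c\eta|\le7\}$. Let $\Op$ be the standard quantization on the cylinder.

\emph{Step 1: normal form.} The $(h,\chi,\psi)$ block of \eqref{symbol} is invertible. Taking its Schur complement and dividing by an elliptic factor gives
\be\label{schur}
\tL_A\equiv S_1\diag(P,1,1,1)S_2,
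\ee
where $S_1,S_2$ are elliptic and $P$ is scalar with principal symbol $p^\flat$.

Parametrize $\Sigma_A$ by $X=-\cos\theta$, $\zeta=2\alpha\eta\sin\theta$, and put $Y_1=Y-\alpha\sin\theta\cos\theta$. In the variables $(\theta,Y_1,\eta)$ the Hamiltonian vector field of $p^\flat$ is
\[
H=4\alpha\eta\,(\pa_\theta-\alpha\pa_{Y_1}).
\]
Since $\alpha\in\DC$, every controlled function $f$ can be written near $\Sigma'$ as
\[
f=\bar f(\eta)+Hf_1+f_2\,p^\flat
\]
with controlled terms. Indeed, $\bar f$ is the mean of $f$ over the torus $\eta=\mathrm{const}$ in $\Sigma_A$. The function $f_1$ is found on $\Sigma_A$ by Fourier series and then extended, and $f_2$ is found by division.

Suppose that the symbol of $P$ is independent of $Y$ below order $\hbar^j$, $j\ge1$, and let $\hbar^jf$ be its next term. Conjugation by $\Op(\exp(-i\hbar^{j-1}f_1))$, followed by left multiplication by $1-\hbar^j\Op(f_2)$, replaces $f$ by $\bar f$ and does not change the earlier terms. After finitely many steps \eqref{schur} holds with the symbol of $P$ independent of $Y$. Write $L^\flat=\diag(P,1,1,1)$.

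\emph{Step 2: the cut-off.} Let $\varphi(\eta)$ equal $1$ for $\frac12\le|c\eta|\le4$ and vanish unless $\frac13\le|c\eta|\le6$. Let $Q^\flat=\Op(\varphi\varphi_1)$, where $\varphi_1$ equals $1$ near $\Sigma'$ and is supported in a thin neighbourhood of it. Near $\Sigma_A$ the symbol of $Q^\flat$ is $\varphi(\eta)$, and $\Op(\varphi)$ commutes with $L^\flat$. So every term of the symbol of $[L^\flat,Q^\flat]$ vanishes near $\Sigma_A$. By ellipticity elsewhere, $[L^\flat,Q^\flat]\equiv RL^\flat$, where the symbol of $R$ is supported in that of $Q^\flat$. Hence
\[
\tL_A\,S_2^{-1}Q^\flat S_2\equiv S_1(Q^\flat+R)S_1^{-1}\,\tL_A .
\]
Summing over the belts, we get uniformly bounded operators $Q,Q'$ with $\tL_AQ\equiv Q'\tL_A$, where $Q$ is microlocally the identity near $\Sigma_A\cap\{\frac23\le|\xi|\le3\}$.

Let $\varphi_0$ equal $1$ on $[1,2]$ and have support in $[\frac23,3]$. By ellipticity off $\Sigma_A$, there is a uniformly bounded $Q''$ with $\varphi_0(\hbar\Lambda)(1-Q)\equiv Q''\tL_A$.

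\emph{Step 3: the estimate.} The symbols of $Q,Q',Q''$ are supported in a fixed compact subset of $\{\frac14<|\xi|<8\}$. Up to negligible errors, $\tP$ may therefore be inserted on either side of them. Using \eqref{good}, we find
\begin{gather*}
\|Qv\|\le N^{55}\|\tL_AQv\|+CN^{-1}\|v\|\le CN^{55}\|\tP L_Av\|+CN^{-1}\|v\|,\\
\|\Pi_N(1-Q)v\|\le C\|\tP L_Av\|+CN^{-1}\|v\| .
\end{gather*}
Adding these gives \eqref{dyadic}.
\end{proof}

\section{\bf Avoiding resonances}\label{sec:tune}

\begin{lemma}\label{lem:measure}
Let $A_1$ be transversal. There are $\rho,N_1,C>0$ such that every $\rho$-curve satisfies
\[
\operatorname{meas}\{\ka:\ \sigma_N(A(\ka))\le t\}\le CN^3t^{1/2}\qquad\text{for }N\ge N_1,\ 0<t\le1 .
\]
\end{lemma}

\begin{proof}
On $\Sigma_{A_0}$ the matrix $\widehat A_0$ has eigenvalues $0$ and $2$. If $n$ is its unit null vector, then $(n,0,0)$ spans the kernel of \eqref{symbol}, and
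\[
2\langle\widehat A_1n,n\rangle=\pa_\ka\det(\widehat A_0+\ka\widehat A_1)\big|_{\ka=0}>0 .
\]
So the symbol of $A_1+C_1\tL_{A_0}^*\tL_{A_0}$ is positive definite on $\{\frac18\le|\xi|\le16\}$ when $C_1$ is large. By G\aa rding's inequality there is $\vartheta>0$ such that, for large $N$,
\be\label{garding}
\langle A_1v,v\rangle+C_1\|L_0v\|^2\ge2\vartheta\|v\|^2,\qquad v\in E_N .
\ee

Cover the parameter interval by $O(t^{-1/2})$ subintervals of length at most $t^{1/2}$. In one of them pick a point $\ka_*$, and consider the Hermitian operators on $E_N$
\[
M(\ka)=\tP\big(L_{A(\ka)}+2C_1(\ka-\ka_*)L_{A(\ka_*)}^2\big)\tP .
\]
We have $\|L_0v\|^2\le2\|L_{A(\ka_*)}v\|^2+2\rho^2\|v\|^2$. For small $\rho$, \eqref{garding} therefore gives $M(\ka)-M(\ka')\ge\vartheta(\ka-\ka')$ whenever $\ka>\ka'$. So each of the $O(N^2)$ ordered eigenvalues increases at rate at least $\vartheta$.

Suppose that $\ka$ is in the subinterval and $\|L_{A(\ka)}v\|\le t$ for a unit vector $v\in E_N$. Then $\|L_{A(\ka_*)}v\|\le Ct^{1/2}$. Since $\|\tP L_{A(\ka_*)}\|\le CN$, we get $\|M(\ka)v\|\le CNt$, so $M(\ka)$ has an eigenvalue in $[-CNt,CNt]$. Such $\ka$ form a set of measure $O(N^3t)$. It remains to sum over the subintervals.
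\end{proof}

\begin{lemma}\label{lem:ae}
Let $c:(0,\infty)\to\mR\setminus\{0\}$ be real analytic and nonconstant. Then $(c(\mu),\mu)$ is Diophantine for almost every $\mu$.
\end{lemma}

\begin{proof}
By Sard's theorem, at almost every $\mu$ the speed is regular and $dc/d\mu\ne0$. By \eqref{pbar}, one of $\pm\frac d{d\mu}A_0$ is then transversal, and near such a point the family $A_0$ is a $\rho$-curve with $\rho$ as small as we please. The first condition in \eqref{dioph} holds almost everywhere nearby by Lemma \ref{lem:geo}(i). For each large dyadic $N$, the second fails on a set of measure $O(N^{-1})$ by Lemma \ref{lem:measure}. The Borel--Cantelli lemma finishes the proof.
\end{proof}

The gap between the exponents in \eqref{dioph} and \eqref{good} allows us to repair a perturbation of size $\delta$ by a much smaller change of $\ka$.

\begin{lemma}\label{lem:select}
Let $(c,\mu)$ be Diophantine, $A_1$ transversal and $\rho$ sufficiently small. Given $\ka_0,C_0>0$, the following holds for all small $\delta>0$. On any $\rho$-curve defined for $|\ka|\le\ka_0$ with $|A(0)-A_0|\le C_0\delta$, there is a good $A(\ka)$ with $|\ka|\le\delta^2$.
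\end{lemma}

\begin{proof}
We show that the $\ka\in[-\delta^2,\delta^2]$ violating \eqref{good} form a set of measure $O(\delta^3)$. On this interval $|A(\ka)-A_0|\le C\delta$, so $\sigma_N(A(\ka))\ge2N^{-8}-C\delta$ for $N\ge N_0$. The second condition in \eqref{good} can thus fail only when $N^{-8}\le C\delta$. By Lemma \ref{lem:measure}, these $N$ exclude a total measure of at most $\sum CN^{-24}=O(\delta^3)$.

Now fix a belt and let $\alpha_0=\alpha(A_0)$. By \eqref{rot1}, $|\alpha(A(\ka))-\alpha_0|\le C_2\delta$ on our interval. Let $I=[\alpha_0-2C_2\delta,\alpha_0+2C_2\delta]$. By \eqref{dioph}, the set $\{|\alpha-j/n|<\gamma n^{-11}\}$ meets $I$ only if $\gamma n^{-3}\le2C_2\delta$. Hence
\[
\operatorname{meas}(I\setminus\DC)\le\sum_{\gamma n^{-3}\le2C_2\delta}Cn^{-10}=O(\delta^3).
\]
So the components of $\mR\setminus\DC$ that meet the middle half of $I$ are contained in $I$, and their total length is $O(\delta^3)$.

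By \eqref{rot1} and continuity, $\alpha(A(\cdot))$ takes every value in $I$ on $[-\ka_0,\ka_0]$. In particular it attains the endpoints of each of these components, and the endpoints belong to $\DC$. By \eqref{rot2}, the preimage of a component of length $l$ has measure at most $4l/|\alpha_1|$. Summing over components and belts completes the proof.
\end{proof}

\section{\bf Paraproducts and a fixed point}\label{sec:fix}

In this section $(c,\mu)$ is Diophantine. We fix a finite group, possibly trivial, of orthogonal automorphisms of $\mE$ that cover isometries of $\mM$ and commute with $\cD$ and $A_0$. Sections are taken to be real and invariant, and fibre maps equivariant.

We use Bony's paraproduct $T_A$ \cite{Bony,Met}, defined on $\mM$ by a partition of unity. It is linear in $A$ and has the following properties.
\begin{enumerate}
\item[(P1)] $\|T_Av\|_s\le C_s\|A\|_{C^0}\|v\|_s$ for all real $s$.
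\item[(P2)] $\|(A-T_A)v\|_k\le C_k\|A\|_{C^{k+1}}\|v\|$ for integers $k\ge0$.
\item[(P3)] If $\cN$ is a smooth fibre-preserving map and $s\ge5$, then $v\mapsto\cN(v)-T_{\pa_v\cN(v)}v$ is $C^1$ from $H^s$ to $H^{2s-3}$, jointly with any finite number of parameters in $\cN$.
\end{enumerate}
The differentiability in (P3) follows from the usual estimates. In local scalar notation, with $n=\pa_v\cN(v)$ and $n_1=\pa_v^2\cN(v)$, the derivative in the direction $\dot v$ is
\[
(n\dot v-T_n\dot v-T_{\dot v}n)+T_{\dot v}(n-T_{n_1}v)+(T_{\dot v}T_{n_1}-T_{\dot vn_1})v .
\]
By Bony's product, paralinearization and composition theorems, this is locally bounded with values in $H^{2s-2}$. It is continuous with values in $H^s$, and hence in $H^{2s-3}$ by interpolation. Derivatives in the parameters are again paralinearization remainders.

Replacing $T_A$ by its adjoint changes it by a bounded bilinear map $H^s\times H^s\to H^{2s-2}$ and preserves (P1)--(P3). After averaging, we may therefore assume that $T_A$ is symmetric and commutes with the group.

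Let $B$ be a linear map from a Euclidean space to smooth sections. For $w=(v,\beta)$ put $\|w\|_s^2=\|v\|_s^2+|\beta|^2$ and
\[
\cT_A=L_0+T_{A-A_0},\qquad\cM_Aw=(\cT_Av+B\beta,\ B^*v),\qquad\cM_0=\cM_{A_0}.
\]

\begin{lemma}\label{lem:inverse}
Suppose that $\cM_0$ is injective on smooth $w$. Then, for good $A$ near $A_0$ and every $s\ge\tau$, the operator $\cM_A$ has an inverse from $H^{s+\tau}$ to $H^s$, bounded uniformly in $A$.
\end{lemma}

\begin{proof}
By (P2), $\|\tP(L_A-\cT_A)\|=O(N^{-2\tau-4})$ on $L^2$. So \eqref{dyadic} holds with $\cT_A$ in place of $L_A$. Consider
\[
R_N:=\tP\cT_A(1-\hP)=\tP(A_0+T_{A-A_0})(1-\hP).
\]
It is $O(N^{-2\tau-4})$ on $L^2$, by (P2) and the separation of the two frequency ranges. It is $O(1)$ on every Sobolev space, by (P1). Interpolation between $L^2$ and $H^{2s-2}$ shows that it is $O(N^{-\tau-2})$ on $H^{s-1}$, for every real $s$. Applying \eqref{dyadic} to $\hP v$ now gives
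\[
N^s\|\Pi_Nv\|\le CN^{s+\tau}\|\tP\cT_Av\|+CN^{s-1}\|\hP v\|+C_sN^{-1}\|v\|_{s-1}.
\]
Summing the squares, we obtain
\be\label{apriori}
\|w\|_s\le C_s\big(\|\cM_Aw\|_{s+\tau}+\|w\|_{s-1}\big)
\ee
for all real $s$, whenever the right side is finite. In particular, distributions in $\ker\cM_A$ are smooth. By iteration, the last term may be replaced by $\|w\|_0$.

The field $A_0$ is good. So \eqref{apriori}, injectivity and the compactness of $L^2\subset H^{-1}$ give $\|w\|_0\le C\|\cM_0w\|_\tau$. By (P1),
\[
\|w\|_0\le C\|\cM_Aw\|_\tau+C|A-A_0|\,\|w\|_\tau\le C\|\cM_Aw\|_{2\tau}+C|A-A_0|\,\|w\|_0 .
\]
For $A$ near $A_0$ the last term is absorbed. Hence $\|w\|_s\le C_s\|\cM_Aw\|_{s+\tau}$ for all $s\ge\tau$.

Since $\cM_A$ is symmetric, a distribution that annihilates $\cM_A(C^\infty)$ lies in $\ker\cM_A$ and so is zero. Thus $\cM_A(C^\infty)$ is dense in $H^{s+\tau}$, and the estimate yields the inverse.
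\end{proof}

\begin{lemma}\label{lem:IFT}
Let $\cN(v,\beta,\ka,a)$ be a smooth fibre-preserving map, defined near the origin, with $\pa_v\cN$ symmetric. Assume that at the origin
\[
\cN=\pa_\ka\cN=0,\qquad\pa_v\cN=A_0,\qquad\pa_\beta\cN=B,\qquad A_1:=\pa_\ka\pa_v\cN\ \text{ is transversal},
\]
and that $\cM_0$ is injective on smooth $w$. For each large $s$ there are $\delta_0,C>0$ with the following property. If $f$ is smooth and $|a|+\|f\|_{s+2\tau}\le\delta\le\delta_0$, then there are $|\ka|\le\delta^2$ and a smooth $w=(v,\beta)$ such that
\begin{gather}
\cD v+\cN(v,\beta,\ka,a)=f,\qquad B^*v=0,\label{abstract}\\
\big\|w-\cM_0^{-1}\big(f-a\,\pa_a\cN(0),\,0\big)\big\|_{s-\tau}\le C\delta^2 .\label{second}
\end{gather}
\end{lemma}

\begin{proof}
Take $s\ge\max(k_*+2,2\tau+3)$. Put $A=\pa_v\cN(v,\beta,\ka,a)$ and
\[
\cR=\cN-A_0v-T_{A-A_0}v-B\beta .
\]
Then \eqref{abstract} is the equation $\cM_Aw=(f-\cR,0)$. By (P2) and (P3), $\cR$ is a $C^1$ function of $(w,\ka,a)$, $w\in H^s$, with values in $H^{s+2\tau}$. It vanishes at the origin together with its derivatives in $w$ and $\ka$.

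Consider the points $(w,\ka,a,f)$ of a small ball in $H^s\times\mR^2\times H^{s+2\tau}$ at which $A$ is good. On this set, which contains the origin, define
\[
\cF(w,\ka,a,f)=\cM_A^{-1}(f-\cR,0).
\]
By the resolvent identity, (P1) and Lemma \ref{lem:inverse}, the norm of $\cM_A^{-1}-\cM_{A'}^{-1}$ from $H^{s+2\tau}$ to $H^s$ is at most $C|A-A'|$. Also, $\|f-\cR\|_{s+2\tau}$ is small on the ball. Given $\vartheta\in(0,\frac12)$, we can therefore shrink the ball so that
\[
\|\cF-\cF'\|_s^2\le\vartheta^2\big(\|w-w'\|_s^2+|\ka-\ka'|^2\big)+C^2\big(|a-a'|^2+\|f-f'\|_{s+2\tau}^2\big)
\]
for any two points of the set.

Kirszbraun's theorem \cite[Chapter 1]{BL} states that a Lipschitz map from any subset of a Hilbert space into a Hilbert space extends to the whole space with the same constant. The right side above is the square of a Hilbert norm. So $\cF$ extends to all $(w,\ka,a,f)$ with the same inequality, and $\cF(0)=0$.

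Fix $(a,f)$. For each $\ka$ the extension is a contraction in $w$, and its fixed point satisfies
\[
\|w(0)\|_s\le2C\delta,\qquad\|w(\ka)-w(\ka')\|_s\le2\vartheta|\ka-\ka'| .
\]
Let $\rho$ be as in Lemma \ref{lem:select}. If $\vartheta$, $\ka_0$ and $\delta_0$ are small, then $A(\ka):=\pa_v\cN(w(\ka),\ka,a)$ is a $\rho$-curve on $|\ka|\le\ka_0$, with $|A(0)-A_0|=O(\delta)$. By Lemma \ref{lem:select}, $A(\ka)$ is good for some $|\ka|\le\delta^2$. For this $\ka$ the point $(w(\ka),\ka,a,f)$ lies in the original domain of $\cF$. Hence $w=w(\ka)$ solves \eqref{abstract}.

If $w\in H^{s'}$ with $s'\ge s$, then $\cR\in H^{s'+2\tau}$ by (P3), and $w\in H^{s'+\tau}$ by Lemma \ref{lem:inverse}. So $w$ is smooth. Finally $\|w\|_s=O(\delta)$, and Taylor's formula in the algebra $H^s$ gives
\[
\cM_0w=\big(f-a\,\pa_a\cN(0)+O(\delta^2),\,0\big).
\]
This proves \eqref{second}.
\end{proof}

\section{\bf Tides and Hough waves}\label{sec:proofs}

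\begin{proof}[Proof of Theorem \ref{thm:tide}]
We first show that, with $c=\mu/\nu$, only countably many $\mu$ admit a smooth $v\ne0$ of nonzero wavenumber in $\ker L_0$.

Such a $v$ has $h\ne0$. Otherwise Lemma \ref{lem:rest}(i) would give $\dv\vu=0$ and $\mu\fco J\vu=imc\,\vu$. On the open set where $\vu\ne0$ we would have $J\vu=\pm i\vu$, and so $\curl\vu=0$. By continuity $\curl\vu=0$ everywhere. Since $\mM$ has no nonzero harmonic vector fields, $v=0$.

In the variables $(\vu,ch,\psi)$, and for fixed $\nu$, the quadratic form of $L_0$ depends on $\mu$ only through the term $c^{-2}(ch)^2$. By symmetry, the heights of kernel elements belonging to different $\mu$ are orthogonal. The claim follows because $L^2$ is separable.

By Lemma \ref{lem:ae}, almost every $\mu$ is outside this countable set and makes $(c,\mu)$ Diophantine. Fix such a $\mu$, take $g\equiv1$ in \eqref{h1}, and substitute
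\[
U=\bar U(\ka,c)+v,\qquad\Phi=\Phi_{\ka,c}-\sum_{i=1}^d\beta_ib_i(\,\cdot\,/c)
\]
into $\cD U+\pa_UW$. The result has the form $\cD v+\cN(v,\beta,\ka)$, where $\pa_v\cN$ is a Hessian, $\cN(0,0,\ka)=0$, $\pa_v\cN(0,0,\ka)=\bar A(\ka,c)$ and $B\beta=\sum\beta_iB_i$. By \eqref{pbar} and \eqref{h1}, on $\Sigma_{A_0}$ we have
\be\label{pdot}
\pa_\ka p_{\bar A}\big|_{\ka=0}=(h_1+2\Omega/c)|\xi|^2=g|\xi|^2 ,
\ee
so $A_1$ is transversal. If $\cM_0w=0$, then the non-zonal part of $v$ vanishes by the choice of $\mu$, and $w=0$ by Lemma \ref{lem:rest}(iii).

Apply Lemma \ref{lem:IFT} with $a=0$ and $f=(0,\delta V,0)$, the index $s$ of the theorem being $s+2\tau$ of the lemma. We get a smooth solution of \eqref{sys} with $U=\delta v_0+O(\delta^2)$ in $H^k$, where $L_0v_0-(0,V,0)\in\cB$. By \eqref{linear}, the first two components of $v_0$ solve the linear tidal equation. The mean of $h$ is zero, because $\int\bar h=0$ and $v\perp(0,1,0)$. Lemma \ref{lem:sys} and division by $\delta$ complete the proof.
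\end{proof}

For free waves we need to separate the speeds of different modes. The expansions for small $\mu$ used below are classical \cite{Hough,LH}.

\begin{lemma}\label{lem:branches}
On the unit sphere with $\fco=z$, the speeds of the eigenfunctions of $\cL$ with wavenumbers $m\ge1$, counted with multiplicity, are the values of countably many real analytic functions $c:(0,\infty)\to\mR\setminus\{0\}$ of $\mu$. None of these functions is constant, and no two are identical.
\end{lemma}

\begin{proof}
The kernel of $\cL$ is zonal for $\mu>0$ \cite[Lemma 6]{CS19}, so $c\ne0$. At $\mu=0$, in wavenumber $m$, the kernel consists of the divergence-free fields, and the resolvent is compact on its complement. The compression of $zJ$ to divergence-free fields has order $-1$. So the resolvents for $\mu$ and for $0$ differ by a compact operator, and the nonzero spectrum of the self-adjoint operator $-i\cL$ is discrete. Its eigenfunctions are smooth, by iteration of the eigenvalue equation and of its consequence $imc\curl\vu=\mu\dv(z\vu)$.

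By Rellich's theorem \cite[Chapter VII]{Kato}, the nonzero eigenvalues locally form analytic branches, and $|m\,dc/d\mu|\le1$. Differentiating $L_0v=0$ along a branch and using Lemma \ref{lem:rest}(ii) gives
\[
\frac\mu c\,\frac{dc}{d\mu}=\frac{\|\vu\|^2-\|h\|^2}{\|\vu\|^2+\|h\|^2}\in[-1,1].
\]
So each branch continues to all of $(0,\infty)$ without vanishing, and $|\mu/c|$ is nondecreasing. Both $c$ and $\nu=\mu/c$ therefore have finite limits as $\mu\to0$. Let $Y_\ell^m$ be the normalized spherical harmonics.

Suppose $c(0)\ne0$. Then $mc(0)=\pm\sqrt{\ell(\ell+1)}$ for some $\ell\ge m$. This is a simple isolated eigenvalue in wavenumber $m$, so exactly one branch starts there. First order perturbation theory gives
\[
\frac{dc}{d\mu}(0)=\frac{\langle-izJ\nabla Y_\ell^m,\nabla Y_\ell^m\rangle}{2m\,\ell(\ell+1)}=-\frac1{2\ell(\ell+1)} .
\]
Thus $c$ is nonconstant, and it determines $\ell$, then $m$, and so the branch.

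Suppose $c(0)=0$, so that $c$ is certainly nonconstant. For $|c|<1$ the equations $f_1=f_2=0$ determine $\vu$ and $h$ from $\psi$. The remaining equation says that $\psi$ is in the kernel of the form
\[
\int_\mM\Big(|\nabla\psi|^2+\nu|\psi|^2+\frac{c^2}{1-c^2r^2}\,|\nu z\psi-\nabla z\cdot\nabla\psi|^2\Big).
\]
Hence $\nu(0)=-\ell(\ell+1)$ for some $\ell\ge m$. By perturbation of this simple eigenvalue, the kernel in wavenumber $m$ is one-dimensional for small $\mu$, and $\nu=-\ell(\ell+1)-K_{\ell m}c^2+O(c^4)$. The Legendre recurrence relations give
\[
K_{\ell m}=\big\|\ell(\ell+1)zY_\ell^m+(1-z^2)\pa_zY_\ell^m\big\|^2=\ell^4\,\frac{(\ell+1)^2-m^2}{4(\ell+1)^2-1}+(\ell+1)^4\,\frac{\ell^2-m^2}{4\ell^2-1}.
\]
This is strictly decreasing in $m$. So again $c$ determines $\ell$, $m$ and the branch.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hough}]
By Lemmas \ref{lem:ae} and \ref{lem:branches}, for almost every $\mu$ all branches take distinct values, and $(c,\mu)$ is Diophantine for each of them. Fix such a $\mu$. Let $e\in\ker L_0$ correspond to the given mode, and let $m$ be its wavenumber.

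\emph{Step 1: the linear operator.} The smooth real sections in $\ker L_0$ with no zonal part form the plane spanned by $e$ and $\pa_\la e$. Let $\iota$ be the reflection $\la\mapsto-\la$. The involution
\[
(\vu,h,\psi)\mapsto(-\iota_*\vu,\ h\circ\iota,\ \psi\circ\iota)
\]
preserves $\cD$, $W$, $\bar U$ and the $B_i$, and it anticommutes with $\pa_\la$. So it acts on that plane as a reflection, and after a rotation we may assume that it fixes $e$. We work with sections invariant under it.

Put $B_0=(\pa_cA_0)e$ and $B\beta=\sum_{i=0}^d\beta_iB_i$. By Lemma \ref{lem:rest}(ii), $\langle B_0,e\rangle\ne0$. Suppose $\cM_0w=0$. Pairing with $e$ gives $\beta_0=0$. The non-zonal part of $v$ is then a multiple of $e$ orthogonal to $B_0$, so it vanishes, and $w=0$ by Lemma \ref{lem:rest}(iii). Thus Lemma \ref{lem:inverse} applies.

\emph{Step 2: the choice of current.} For $g$ in \eqref{h1}, let $\dot A=\pa_\ka\bar A(0,c)$. The section $\dot Ae$ has no zonal part. So Lemmas \ref{lem:inverse} and \ref{lem:rest}(iii) give a smooth $v_1$ with no zonal part, and a number $c_1$, such that
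\be\label{v1}
L_0v_1+c_1B_0+\dot Ae=0,\qquad c_1=c_1(g)=-\frac{\langle\dot Ae,e\rangle}{\langle B_0,e\rangle}.
\ee
Thus the current shifts the speed of the mode at the rate $c_1$. By \eqref{pbar} and \eqref{pdot}, the field $A_1=\dot A+c_1\pa_cA_0$ is transversal if
\be\label{gcond}
g-2c_1(g)/c>0\qquad\text{on }\{|c|r\ge1\}.
\ee

We claim that some $g\in C_c^\infty(-1,1)$ satisfies \eqref{gcond}. By \eqref{ODE}, $e$ is real analytic away from the poles. Differentiate \eqref{Abar} in $\ka$, and use \eqref{h1} to eliminate $\Omega$ and the derivatives of $h_1$. This expresses $c_1(g)$ as the integral of a linear combination of $g,g',g'',h_1$, with bounded coefficients that are analytic on $(-1,1)$. Integrate by parts in the terms with $g',g''$, and insert the variation of constants formula for $h_1$. We obtain
\[
c_1(g)=\int_{-1}^1Kg\,dz,\qquad K\text{ real analytic on }(-1,1).
\]
If $K\equiv0$, take $g=1$ on $\{|c|r\ge1\}$. Otherwise $K$ does not vanish identically on the open set $\{|c|r<1\}$, and we take $g$ supported there with $c_1(g)=-c$. This proves the claim.

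\emph{Step 3: the nonlinear problem.} Consider \eqref{sys} with $V=0$, speed $\tilde c=c+\ka c_1+\beta_0$, and
\[
U=\bar U(\ka,\tilde c)+a(e+\ka v_1+v),\qquad\Phi=\Phi_{\ka,\tilde c}-a\sum_{i=1}^d\beta_ib_i(\,\cdot\,/c).
\]
The expression $\cD U+\pa_UW$ vanishes at $a=0$. So it equals $a\big(\cD v+\cN(v,\beta,\ka,a)\big)$, with $\cN$ smooth and $\pa_v\cN=\pa_U^2W$. At $a=0$,
\[
\cD v+\cN=\big(\cD+\bar A(\ka,\tilde c)\big)(e+\ka v_1+v)+\sum_{i=1}^d\beta_i\big(B_i+O(|\ka|+|\beta_0|)\big).
\]
Together with \eqref{v1} and \eqref{gcond}, this verifies the hypotheses of Lemma \ref{lem:IFT}.

Apply that lemma with $a=\delta$ and $f=0$. We get a smooth solution $U=\delta e+O(\delta^2)$ in $H^k$. Its height has mean zero, since this is true of $\bar U$, $e$, $v_1$ and $v$. The section $\pa_a\cN(0)=\frac12\pa_U^3W(0)(e,e)$ contains only the wavenumbers $0,\pm2m$, so it is orthogonal to $e$. The $\beta_0$ component of $\cM_0^{-1}(\pa_a\cN(0),0)$ therefore vanishes, and \eqref{second} gives $\tilde c=c+O(\delta^2)$. Lemma \ref{lem:sys} and division by $\delta$ complete the proof.
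\end{proof}

\section{\bf The geometry of the characteristics}\label{sec:geo}

It remains to prove Lemma \ref{lem:geo}. We use the local conjugacy theorem for circle maps \cite{Moser,Herman} in the following form. Given $\gamma$ and $k$, there is $k'$ with this property. A circle diffeomorphism with rotation number in $\DC$ that is sufficiently $C^{k'}$-close to the corresponding rotation is conjugate to it. The conjugacy tends to the identity in $C^k$ as the $C^{k'}$ distance tends to zero, uniformly over $\DC$.

\medskip\noindent\emph{The rotation number and part (i).}
We have $p_{A_0}=r^2\xi_z^2-(c^2-r^{-2})\xi_\la^2$. Since $c$ is regular, the discriminant has simple zeros on the boundary circles of the belts. For $A$ near $A_0$ these circles persist as graphs over $\la$, and $p_A$ is positive definite outside the deformed belts. Fix a belt, and choose a coordinate $x$, affine in $z$ for each $\la$, in which it is $|x|\le1$. Then
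\[
p_A=\mathsf a\big((\xi_x+\mathsf b\,\xi_\la)^2-\mathsf k^2(1-x^2)\xi_\la^2\big),
\]
where $\mathsf a>0$, $\mathsf k>0$ and $\mathsf b$ are controlled functions of $(x,\la)$.

Put $x=-\cos\theta$, so that a torus covers the belt twice, with folds at the sonic lines. The null covectors are the multiples of
\[
d\la+(\mathsf k\sin\theta-\mathsf b)\,dx=d\la+\omega_A\,d\theta,\qquad\omega_A:=\mathsf k\sin^2\theta-\mathsf b\sin\theta .
\]
The two families of characteristics thus join into the single flow $d\la/d\theta=-\omega_A(\theta,\la)$. The map $A\mapsto\omega_A$ is $C^1$ from $C^{k_*}$ to any prescribed $C^k$ when $k_*$ is large. Let $\alpha(A)$ be the long-time average of $\omega_A$ along a trajectory. This is the negative of the rotation number of the flow, so it is independent of the trajectory and continuous in $A$.

If $A$ is rotation-invariant, then $2\pi\alpha(A)=\int_0^{2\pi}\mathsf k\sin^2\theta\,d\theta$. This is the area of the region $\{p_A\le0\}$ over the belt in the $(z,\xi_z)$ plane $\xi_\la=1$. The gradient of $p_{A_0}$ does not vanish on the boundary of this region. A transversal perturbation moves the whole boundary inwards at positive speed, so
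\[
\alpha_1:=\pa_\ka\alpha(A_0+\ka A_1)\big|_{\ka=0}<0 .
\]
Since $p_{A_0}$ depends only on $c$, and $-c\,\pa_cA_0$ is transversal, part (i) follows.

\medskip\noindent\emph{A first integral and part (iii).}
Let $\alpha=\alpha(A)\in\DC$. The return map to $\theta=0$ is close to a rotation, so the conjugacy theorem applies. Extending the conjugacy as a constant along trajectories gives a controlled function $\Gamma(\theta,\la)$ with
\be\label{Gamma}
\pa_\theta\Gamma=\omega_A\,\pa_\la\Gamma,\qquad\Gamma-\la-\alpha\theta\ \text{ doubly periodic}.
\ee
As $A\to A_0$, $\Gamma$ tends to $\la+\int_0^\theta\omega_{A_0}$ in any prescribed $C^k$ norm on bounded sets.

Along a trajectory of another field $A'$ we have $d\Gamma/d\theta=(\omega_A-\omega_{A'})\pa_\la\Gamma$. By \eqref{Gamma}, the long-time average of this quantity is $\alpha(A)-\alpha(A')$. On a $\rho$-curve, uniformly as $\rho\to0$,
\[
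\omega_{A(\ka)}-\omega_{A(\ka')}=(\ka-\ka')\big(\omega_1(\theta)+o(1)\big),\qquad\pa_\la\Gamma=1+o(1),
\]
where $\omega_1$ is independent of $\la$ and has mean $\alpha_1$. This proves \eqref{rot2}. Similarly,
\[
\omega_{A(\ka)}=\omega_{A_0}(\theta)+\ka\big(\omega_1(\theta)+o(1)\big)+O(|A(0)-A_0|),
\]
and averaging along a trajectory proves \eqref{rot1}.

\medskip\noindent\emph{Coordinates across the sonic lines and part (ii).}
What follows is a global version of the classical reduction of an equation of mixed type to Tricomi's form. Split $\Gamma=Y+S$ into its even and odd parts in $\theta$. Then $S-\alpha\theta$ is odd and periodic, so it vanishes for $\theta\in\pi\mathbb Z$. Therefore $\pa_\la S/\sin\theta$ is controlled and small. The even part of \eqref{Gamma} is
\[
\pa_\theta S=\Big(\mathsf k\,\pa_\la Y-\mathsf b\,\frac{\pa_\la S}{\sin\theta}\Big)\sin^2\theta ,
\]
and the factor in parentheses is bounded below by a positive constant.

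Define $\Theta(\theta,\la)$ by
\[
\alpha(\Theta-\sin\Theta\cos\Theta)=S .
\]
Near $\theta=j\pi$, subtract $\alpha j\pi$ from both sides. The left side becomes $(\Theta-j\pi)^3$ times a positive smooth function. The right side becomes $(\theta-j\pi)^3$ times a positive controlled function. Taking cube roots shows that $\Theta$ is controlled and $\pa_\theta\Theta>0$ there, and the same is clear away from these points. Moreover, $\Theta-\theta$ is odd and periodic.

The functions $X=-\cos\Theta$ and $Y$ are even and periodic in $\theta$. An even $C^{2k}$ function is a $C^k$ function of the square of its argument, with a corresponding bound \cite{Wh}. So $X$ and $Y$ are controlled functions of $(x,\la)$ on the closed belt. As $A\to A_0$ they tend to a pair $(X_0(x),\la)$ with $dX_0/dx>0$ on $[-1,1]$. Extend $X_0$ smoothly, and extend the differences by a bounded linear extension operator. This gives coordinates on a fixed neighbourhood of the belt.

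Over the belt, the null covectors of $p_A$ are the multiples of
\[
dY\pm dS=dY\pm2\alpha\sqrt{1-X^2}\,dX .
\]
These are exactly the null covectors of $p^\flat$. Outside the belt both forms are positive definite. So $p_A$ and $p^\flat$ vanish simply on the same hypersurface, and their ratios are controlled. Finally, for $A=A_0$ we have $\eta=\xi_\la$ and $|\xi|=|c\,\xi_\la|$ on $\Sigma_{A_0}$. The last assertion of part (ii) follows by continuity.\hfill$\square$

\end{document}
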